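# Lipschitz conjugate variables and microstates free entropy: a short proof by Hamiltonian flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dabrowski proved that a Connes-embeddable $N$-tuple with Lipschitz conjugate variables has microstates free entropy dimension $N$. We give a short proof without stochastic calculus. A commutator estimate integrates the Hamiltonian system $\dot X=S$, $\dot S=-\xi$, and a Gaussian shift turns this flow into a volume bound. The same proof gives a stronger conclusion: the microstates free entropy is finite and satisfies the sharp inequality $\chi(X)\ge\frac N2\log\big(2\pi eN/\Phi^*(X)\big)$.

## 1. Introduction

Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$, generated by algebraically free self-adjoint elements $X=(X_1,\dots,X_N)$. Put $H=L^2(M,\tau)$, and make $H\otimes H$ a bimodule by $x(a\otimes b)y=xa\otimes by$. Inner products are linear in the second variable. We write $\|\cdot\|_2$ for Hilbert norms, including those of tuples, and $\|\cdot\|_\infty$ for the operator norm, maximized over the entries of a tuple.

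The free difference quotient $\partial_j$ is the derivation on polynomials in $X$ with $\partial_jX_i=\delta_{ij}\,1\otimes1$. The *conjugate variables* are the vectors $\xi_j=\partial_j^*(1\otimes1)\in H$, if they exist. In that case $\Phi^*(X)=\|\xi\|_2^2$ is the free Fisher information, and $\partial=(\partial_1,\dots,\partial_N)$ is closable [V4]. We denote its closure by $\partial$ as well. Following [D2], $X$ has *Lipschitz conjugate variables* if
$$\xi_j\in\operatorname{Dom}\partial\quad\text{and}\quad\partial_i\xi_j\in M\bar\otimes M^{op}\subset H\otimes H\qquad\text{for all }i,j.$$
The definitions of the microstates quantities $\chi$ and $\delta_0$ are recalled in Section 5.

**Theorem 1.** *Suppose that $X$ has Lipschitz conjugate variables and that $M$ is $\mathcal R^\omega$-embeddable. Then*

(i) $\delta_0(X)=N$;

(ii) $\displaystyle\chi(X)\ge\frac N2\log\frac{2\pi eN}{\Phi^*(X)}>-\infty.$

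Equality holds in (ii) for a free semicircular family.

### Previous results

Shlyakhtenko [Sh] proved (i) when the $\xi_j$ are power series with a sufficiently large radius of convergence.

Part (i) is the main theorem of Dabrowski [D2, Corollary 25]. His proof develops a solution theory for a free stochastic partial differential equation, proves boundedness and stationarity of the solutions by free Itô calculus, and then applies the dimension estimate [Sh, Theorem 16]. I know of no other proof at this generality, and recent work [Di] still uses this one. The more general dilations of [D3] do not give microstates bounds without similar additional conditions.

Voiculescu [V4] proved inequality (ii) for the non-microstates entropy $\chi^*$. This does not imply (ii), since $\chi\le\chi^*$ [BCG] and the inequality can be strict even when both sides are finite [O, J].

### What is new

The proof has two steps.

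1. Let $S$ be a semicircular family free from $X$. We integrate $\dot X=S$, $\dot S=-\xi$ inside $W^*(X,S)$. This gives a copy of $X$ within $O(t^2)$ of $X+tS$, and replaces all the stochastic analysis.
2. A Gaussian shift shows that shrinking a neighbourhood of the microstates from radius $2r$ to radius $r$ costs only $O(r)$ in entropy. These costs are summable over dyadic scales. This replaces [Sh, Theorem 16] and also gives (ii), which to my knowledge is new.

The Hamiltonian vector field is due to Shlyakhtenko [Sh, Appendix]. He integrated it for polynomial coefficients by Voiculescu's method of analytic vectors [V5], and pointed out the difficulty of doing so in general. Our observation is that its generator has the form $\partial^*J\partial$ with $J$ a constant antisymmetric matrix. Nelson's commutator argument, in the form given by Faris and Lavine [FL], therefore applies. The passage from a unitary group to homomorphisms is in the spirit of Bratteli and Robinson [BR].

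The Bochner identity of Section 3 is a weak form of Dabrowski's almost-commutation formula [D2, §2.2]. The boundedness of $(1\otimes\tau)\partial_j$ used there is also his idea [D1]. Both are proved here, and no result of [D1, D2, D3, Sh] is assumed. We use only standard operator theory, elementary properties of freeness, and the facts (F1) and (F2) stated in Section 5. The Brunn–Minkowski inequality is used for the constant in (ii).

## 2. Preliminaries

In Sections 2–4, $Z=(Z_1,\dots,Z_d)$ is any tuple with Lipschitz conjugate variables $\zeta_1,\dots,\zeta_d$. We write $M=W^*(Z)$, $H=L^2(M)$ and $\mathcal P=\mathbb C\langle Z\rangle$. The symbol $\odot$ denotes the algebraic tensor product. Eventually $Z$ will be $(X,S)$.

On $\mathcal P$, put $\ell_j=(1\otimes\tau)\partial_j$ and $r_j=(\tau\otimes1)\partial_j$. Inspecting monomials gives the first identity below, and taking partial traces gives the other two:
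$$(\partial_i\otimes1)\partial_j=(1\otimes\partial_j)\partial_i,\qquad\partial_i\ell_j=(1\otimes\ell_j)\partial_i,\qquad\partial_ir_j=(r_j\otimes1)\partial_i.\tag{1}$$
Expanding $\langle\zeta_j,a^*pb^*\rangle=(\tau\otimes\tau)\partial_j(a^*pb^*)$ by the Leibniz rule gives Voiculescu's formula [V4]:
$$\partial_j^*(a\otimes b)=a\zeta_jb-(\ell_ja)b-a(r_jb)\qquad(a,b\in\mathcal P).\tag{2}$$

Set
$$W=\operatorname{Dom}\partial,\qquad\|x\|_W^2=\|x\|_2^2+\|\partial x\|_2^2,\qquad\Delta=\partial^*\partial,\qquad\mathcal C=M\cap\operatorname{Dom}\Delta.$$
By definition $\mathcal P$ is dense in $W$, and (2) shows that $\mathcal P\subset\mathcal C$. By closure, the Leibniz rule holds when one factor is in $\mathcal P$ and the other is in $W$. Also $\partial_j(x^*)=(\partial_jx)^\dagger$, where $(a\otimes b)^\dagger=b^*\otimes a^*$. Hence $\Delta$ commutes with $x\mapsto x^*$.

Say that $x_k\to x$ *boundedly* if $x_k\to x$ in $H$ and $(x_k)$ is bounded in both $M$ and $W$. In this case $x\in M\cap W$ and $\partial x_k\to\partial x$ weakly. Moreover, the left and right actions of $x_k$ and $x_k^*$ converge strongly on $H$ and on $H\otimes H$.

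Let $f_R(s)=\max(-R,\min(s,R))$. For self-adjoint $x,y\in H$ with $\|y\|_\infty\le R$,
$$\langle x-f_R(x),y-f_R(x)\rangle=\tau\big((x-R)_+(y-R)\big)-\tau\big((x+R)_-(y+R)\big)\le0.$$
So $x\mapsto f_R(x)$ is the nearest-point projection onto the closed convex set of such $y$. In particular it is a $\|\cdot\|_2$-contraction.

The next lemma is standard in the theory of Dirichlet forms [DL]. We include its proof.

**Lemma 2.**

(a) *If $x=x^*\in W$, there are self-adjoint $p_k\in\mathcal P$ and real polynomials $g_k$ such that $p_k\to x$ in $W$ and $g_k(p_k)\to f_R(x)$ boundedly. Moreover, $\|\partial f_R(x)\|_2\le\|\partial x\|_2$.*

(b) *Every element of $M\cap W$ is a bounded limit of elements of $\mathcal P$. The space $M\cap W$ is a $*$-algebra on which $\partial$ is a derivation.*

(c) *$\mathcal C$ is a core for $\Delta$.*

*Proof.* (a) Choose self-adjoint $p_k\to x$ in $W$. Choose $g_k$ with $|g_k-f_R|\le1/k$ and $|g_k'|\le1$ on an interval containing the spectrum of $p_k$. The vector $\partial g_k(p_k)$ is obtained from $\partial p_k$ by applying the divided difference $(g_k(s)-g_k(t))/(s-t)$, evaluated at the commuting left and right actions of $p_k$. Hence $\|\partial g_k(p_k)\|_2\le\|\partial p_k\|_2$. Since $f_R(p_k)\to f_R(x)$ in $H$, both assertions follow.

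(b) For the first assertion, apply (a) with large $R$ to the real and imaginary parts. If $x,y\in M\cap W$ and $q_k\in\mathcal P$ converge boundedly to $x$, pass to the weak limit in $\partial(q_ky)=(\partial q_k)y+q_k\partial y$.

(c) For $y=y^*\in M$, the self-adjoint vector $x=(1+\Delta)^{-1}y$ is the unique minimizer of $\|x-y\|_2^2+\|\partial x\|_2^2$ on $W$. With $R=\|y\|_\infty$, replacing $x$ by $f_R(x)$ increases neither term. Thus $x\in M$, and $\mathcal C$ contains the core $(1+\Delta)^{-1}M$. ∎

## 3. A Bochner identity

Let $K_{ij}$ be right multiplication by $\partial_i\zeta_j$ on $L^2(M\bar\otimes M^{op})=H\otimes H$, so that
$$K_{ij}(a\otimes b)=a(\partial_i\zeta_j)b.$$
By the Lipschitz hypothesis, $K=(K_{ij})$ is a bounded operator on $(H\otimes H)^d$. Put $\kappa=\|K\|$.

For $U\in(\mathcal P\odot\mathcal P)^d$, define
$$\nabla U=\big((\partial_i\otimes1)U_j,\ (1\otimes\partial_i)U_j\big)_{i,j}.$$
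By (2), $\nabla$ has a densely defined adjoint. Let $W_2$ be the domain of its closure, with the graph norm. It contains $(W\odot W)^d$.

**Proposition 3.** *The operator $\partial^*$ is defined and bounded from $W_2$ to $H$. If $x\in\operatorname{Dom}\Delta$, then $\partial x\in W_2$ and*
$$\langle\partial^*V,\Delta x\rangle=\langle\nabla V,\nabla\partial x\rangle+\langle V,K\partial x\rangle\qquad(V\in W_2).\tag{3}$$

*Proof.* **Step 1: polynomials.** Apply $\partial_i$ to (2) and use (1). Three of the resulting terms contain $\partial_ia$, three contain $\partial_ib$, and one contains $\partial_i\zeta_j$. Grouped in this way and compared with (2), they give
$$\partial_i\partial_j^*(a\otimes b)=(1\otimes\partial_j^*)(\partial_ia\otimes b)+(\partial_j^*\otimes1)(a\otimes\partial_ib)+K_{ij}(a\otimes b).\tag{4}$$
Consequently, for $U,V\in(\mathcal P\odot\mathcal P)^d$,
$$\begin{aligned}\langle\partial^*V,\partial^*U\rangle={}&\sum_{i,j}\langle(1\otimes\partial_j)V_i,(\partial_i\otimes1)U_j\rangle\\&+\sum_{i,j}\langle(\partial_j\otimes1)V_i,(1\otimes\partial_i)U_j\rangle+\langle V,KU\rangle.\end{aligned}\tag{5}$$
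Taking $U=V$ gives $\|\partial^*V\|_2^2\le\|\nabla V\|_2^2+\kappa\|V\|_2^2$, which proves the first assertion. Taking $U=\partial x$ and using the first identity in (1) proves (3) for $x\in\mathcal P$.

It remains to pass from $\mathcal P$ to $\operatorname{Dom}\Delta$. This needs an argument, because we do not know that $\mathcal P$ is a core for $\Delta$.

**Step 2: a formula for $\partial_j^*$ on $W\odot W$.** In (5), let $U=V$ have a single nonzero entry, equal to $a\otimes1$ or $1\otimes a$ with $a\in\mathcal P$. Both sums vanish. So $\partial_j^*(a\otimes1)$ and $\partial_j^*(1\otimes a)$ have norm at most $\sqrt\kappa\,\|a\|_2$. These vectors are $\ell_j^*a$ and $r_j^*a$, so $\ell_j$ and $r_j$ extend to bounded operators on $H$.

By (4) and (1), for $a\in\mathcal P$,
$$\partial_i\ell_j^*a=(1\otimes\ell_j^*)\partial_ia+K_{ij}(a\otimes1),\qquad\partial_ir_ja=(r_j\otimes1)\partial_ia.$$
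Hence $\ell_j^*$ and $r_j$ map $W$ into $W$. Formula (2) now reads
$$\partial_j^*(a\otimes b)=(\ell_j^*a)b-a(r_jb).\tag{6}$$
It extends to all $a,b\in W$: under polynomial approximation in $W$, the left side converges in $L^2$ by Step 1, and the right side converges in $L^1$.

**Step 3: passing to the limit in $x$.** For $b,x\in\mathcal C$ and $c\in W$, we have
$$\langle cb,\Delta x\rangle=\langle(\partial c)b,\partial x\rangle+\langle\Delta b,c^*x\rangle-\langle\partial b,\partial(c^*)\,x\rangle.\tag{7}$$
For $c\in\mathcal P$, this follows by expanding $\langle\partial(cb),\partial x\rangle$ and substituting $c^*\partial x=\partial(c^*x)-\partial(c^*)x$. Every term is continuous in $c\in W$, so (7) holds in general.

The right side of (7) is continuous under bounded convergence in $x$. Thus $x\mapsto\langle cb,\Delta x\rangle$ is continuous on $\mathcal C$ under bounded convergence. Taking adjoints gives the same for $x\mapsto\langle bc,\Delta x\rangle$. By (6), it also holds for $x\mapsto\langle\partial^*V,\Delta x\rangle$ whenever $V\in(\mathcal C\odot\mathcal C)^d$.

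Let $\Delta_2=\Delta\otimes1+1\otimes\Delta$ act entrywise on $(\mathcal C\odot\mathcal C)^d$. For $V$ in this space and $U\in W_2$, we have $\langle\nabla V,\nabla U\rangle=\langle\Delta_2V,U\rangle$. So Step 1 gives
$$\langle\partial^*V,\Delta x\rangle=\langle\Delta_2V,\partial x\rangle+\langle V,K\partial x\rangle\qquad\big(V\in(\mathcal C\odot\mathcal C)^d\big)\tag{8}$$
for $x\in\mathcal P$. By Lemma 2(b) and the continuity just proved, (8) holds for $x\in\mathcal C$. By Lemma 2(c), it holds for $x\in\operatorname{Dom}\Delta$.

**Step 4: regularity.** Fix $x\in\operatorname{Dom}\Delta$. The Riesz representation theorem gives $U\in W_2$ such that
$$\langle V,U\rangle+\langle\nabla V,\nabla U\rangle=\langle\partial^*V,\Delta x\rangle+\langle V,(1-K)\partial x\rangle\qquad(V\in W_2).$$
By (8), $U-\partial x$ is orthogonal to $(1+\Delta_2)(\mathcal C\odot\mathcal C)^d$. This space is dense: since $\mathcal C$ is a core for $\Delta$, the positive operator $\Delta_2$ is essentially self-adjoint on $\mathcal C\odot\mathcal C$ [RS, Theorem VIII.33]. Therefore $\partial x=U\in W_2$, and the last display is (3). ∎

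## 4. The Hamiltonian flow

**Proposition 4.** *Let $J$ be a real antisymmetric $d\times d$ matrix. The operator $D=\partial^*J\partial$ is defined and essentially skew-adjoint on $\operatorname{Dom}\Delta$. For every $t$, the unitary $\alpha_t=e^{t\bar D}$ restricts to a unital trace-preserving $*$-homomorphism $\mathcal P\to M$.*

*Proof.* **Step 1: the unitary group.** For $x\in\operatorname{Dom}\Delta$, Proposition 3 gives $J\partial x\in W_2\subset\operatorname{Dom}\partial^*$. So $D$ is defined, and it is skew-symmetric because $J^*=-J$.

Take $V=J\partial x$ in (3). The term $\langle\nabla J\partial x,\nabla\partial x\rangle$ is purely imaginary, since $\nabla$ acts entrywise. With $C=\kappa\|J\|$ we obtain the key estimate
$$|\operatorname{Re}\langle Dx,(1+\Delta)x\rangle|\le C\|x\|_W^2.\tag{9}$$

Let $\lambda$ be real with $|\lambda|>C$, and let $u$ be orthogonal to the range of $\lambda-D$. Write $u=(1+\Delta)x$. Then
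$$0=\operatorname{Re}\langle(\lambda-D)x,u\rangle=\lambda\|x\|_W^2-\operatorname{Re}\langle Dx,(1+\Delta)x\rangle,$$
so $x=0$ by (9). This holds for both signs of $\lambda$, so $\bar D$ is skew-adjoint.

The operator $D$ kills $1$ and commutes with $*$. Hence $\alpha_t$ fixes $1$, preserves $\tau$, and commutes with $*$. We write $x_t=\alpha_tx$.

**Step 2: $\alpha_t$ preserves $W$.** For $u\in\operatorname{Dom}\bar D$, put $y(t)=(1+\Delta)^{-1}u_t$ and $\varphi(t)=\langle u_t,(1+\Delta)^{-1}u_t\rangle=\|y(t)\|_W^2$. Then
$$\varphi'(t)=2\operatorname{Re}\langle y(t),\bar Du_t\rangle=-2\operatorname{Re}\langle Dy(t),(1+\Delta)y(t)\rangle,$$
so $|\varphi'|\le2C\varphi$ by (9). By Gronwall's lemma and density,
$$\|(1+\Delta)^{-1/2}u_t\|_2\le e^{C|t|}\|(1+\Delta)^{-1/2}u\|_2\qquad(u\in H).$$
For $x\in W$ this gives
$$|\langle x_t,u\rangle|=|\langle x,u_{-t}\rangle|\le e^{C|t|}\|x\|_W\|(1+\Delta)^{-1/2}u\|_2\qquad(u\in H).$$
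Hence $x_t\in\operatorname{Dom}(1+\Delta)^{1/2}=W$.

**Step 3: two algebraic identities.** Identify $H\otimes H$ with the Hilbert–Schmidt operators on $H$ by $a\otimes b\mapsto a\,\tau(b\,\cdot)$. The bimodule actions become compositions, and $\dagger$ becomes the adjoint. Define a continuous antisymmetric bilinear form on $W$ by
$$\Omega(y,x)=\langle\partial(y^*),J\partial x\rangle=\sum_{i,j}J_{ij}\operatorname{Tr}(\partial_iy\,\partial_jx).$$
For $x\in\mathcal P$, the curve $x_t$ is $C^1$ in $H$ and lies in $W$. It satisfies
$$\tau(y\dot x_t)=\Omega(y,x_t)\qquad(y\in W).\tag{10}$$
Indeed, for $y\in\mathcal P$ both sides equal $-\langle D(y^*),x_t\rangle$, and $\mathcal P$ is dense in $W$.

For $a,b,c\in M\cap W$, put $\theta(a,b,c)=\sum_{i,j}J_{ij}\operatorname{Tr}(a\,\partial_ib\,\partial_jc)$. The Leibniz rule, cyclicity of $\operatorname{Tr}$ and antisymmetry of $J$ give $\Omega(ab,c)=\theta(a,b,c)-\theta(b,c,a)$. Summing cyclically,
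$$\Omega(ab,c)+\Omega(bc,a)+\Omega(ca,b)=0.\tag{11}$$

For $p\in\mathcal P$, the expression
$$\operatorname{Tr}\big(\partial_i(p^n)\,\partial_jp\big)=\sum_{k+l=n-1}\operatorname{Tr}\big(p^k(\partial_ip)\,p^l(\partial_jp)\big)$$
is symmetric in $i,j$. So $\Omega(g(p),p)=0$ for every polynomial $g$. In Lemma 2(a), $p_k$ converges strongly in $W$ and $g_k(p_k)$ converges weakly in $W$. Therefore
$$\Omega(f_R(x),x)=0\qquad(x=x^*\in W).\tag{12}$$

**Step 4: boundedness and multiplicativity.** Let $x=x^*\in\mathcal P$ and $R=\|x\|_\infty$. In a real Hilbert space, half the squared distance to a closed convex set is $C^1$, with gradient the identity minus the nearest-point projection. So (10) and (12) give
$$\frac d{dt}\,\tfrac12\|x_t-f_R(x_t)\|_2^2=\Omega(x_t-f_R(x_t),x_t)=0.$$
The distance vanishes at $t=0$, so $\|x_t\|_\infty\le R$ for all $t$.

For $a,b,c\in\mathcal P$, the curves $a_t,b_t,c_t$ are therefore bounded in $M$, lie in $W$, and are $C^1$ in $H$. We may thus differentiate their product under the trace. By (10) and (11),
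$$\frac d{dt}\tau(a_tb_tc_t)=\Omega(b_tc_t,a_t)+\Omega(c_ta_t,b_t)+\Omega(a_tb_t,c_t)=0.$$
Applying this to $(a,b,c)$ and to $(ab,1,c)$ gives $\tau(a_tb_tc_t)=\tau(abc)=\tau((ab)_tc_t)$. Since $\alpha_t\mathcal P$ is dense in $H$, we conclude that $(ab)_t=a_tb_t$. ∎

**Corollary 5.** *Let $X$ have Lipschitz conjugate variables $\xi$, and put $\sigma=\Phi^*(X)^{1/2}$. Let $S=(S_1,\dots,S_N)$ be a standard free semicircular family, free from $X$. For every $t>0$ there is a self-adjoint tuple $Y$ in $W^*(X,S)$, with the same moments as $X$, such that*
$$\|Y-X-tS\|_2\le\sigma t^2/2.$$

*Proof.* Free subalgebras generate their algebraic free product when the trace is faithful, so $Z=(X,S)$ is algebraically free.

Its conjugate variables are $\zeta=(\xi,S)$; see [V4, §3]. To check this, test $\langle\zeta_j,w\rangle=(\tau\otimes\tau)\partial_jw$ on alternating products $w$ of centred elements of $\mathbb C\langle X\rangle,\mathbb C[S_1],\dots,\mathbb C[S_N]$. If $w$ lies in the algebra containing $Z_j$, the identity is the definition of $\xi$ or the Catalan recursion for semicircular moments. Otherwise both sides vanish by freeness.

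These conjugate variables are Lipschitz. Indeed, polynomials in $X$ that approximate $\xi_j$ in the graph norm for $X$ also do so in the graph norm for $Z$, and each $\partial_i\zeta_j$ is $\partial_i\xi_j$, $1\otimes1$ or $0$.

Apply Proposition 4 to
$$D=\sum_{i=1}^N\big(\partial_{S_i}^*\partial_{X_i}-\partial_{X_i}^*\partial_{S_i}\big),$$
for which $DX_i=S_i$ and $DS_i=-\xi_i$. The tuple $Y=\alpha_tX$ has the same moments as $X$, and Taylor's formula in $L^2$ gives
$$Y-X-tS=-\int_0^t(t-s)\,\alpha_s\xi\,ds.$$
Since $\|\alpha_s\xi\|_2=\sigma$, the estimate follows. ∎

Note that $\sigma>0$, because $\langle\xi_i,X_i\rangle=1$.

## 5. From the flow to microstates

### Definitions and two standard facts

On $(M_n^{sa})^N$, the norm $\|\cdot\|_2$ and its inner product use the normalized trace. Lebesgue measure $\operatorname{vol}$ uses the unnormalized Hilbert–Schmidt norm, as in [V2]. For a sequence $E=(E_n)$ of Borel sets $E_n\subset(M_n^{sa})^N$, put
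$$h(E)=\limsup_{n\to\infty}\Big(\frac1{n^2}\log\operatorname{vol}E_n+\frac N2\log n\Big).$$
Let $\mathbb B_\varepsilon$ denote the open $\|\cdot\|_2$-balls of radius $\varepsilon$ about $0$. By Stirling's formula,
$$h(\mathbb B_\varepsilon)=N\log(\beta\varepsilon),\qquad\beta=\sqrt{2\pi e/N},\tag{13}$$
and here the limit superior is a limit.

The set $\Gamma_R(X;m,n,\gamma)$ consists of the tuples $A\in(M_n^{sa})^N$ with $\|A\|_\infty\le R$ whose moments of degree at most $m$ differ from those of $X$ by less than $\gamma$. The set $\Gamma_R(Y:S;m,n,\gamma)$ is the projection of $\Gamma_R(Y,S;m,n,\gamma)$ onto the $Y$-coordinates. Voiculescu's definitions [V2, V3] are
$$\chi(X)=\sup_R\inf_{m,\gamma}h\big(\Gamma_R(X;m,\cdot,\gamma)\big),\qquad\chi(Y:S)=\sup_R\inf_{m,\gamma}h\big(\Gamma_R(Y:S;m,\cdot,\gamma)\big),$$
$$\delta_0(X)=N+\limsup_{t\downarrow0}\frac{\chi(X+tS:S)}{|\log t|}.$$

From now on $X$ satisfies the hypotheses of Theorem 1. Fix $R>\|X\|_\infty$ and write $\Gamma^k_n=\Gamma_R(X;k,n,1/k)$. A *model* is a sequence $A_k\in\Gamma^k_{n_k}$ with $n_1<n_2<\cdots$. Let $G_n$ be an $N$-tuple of independent GUE matrices, with joint density proportional to $\exp(-n^2\|x\|_2^2/2)$. We use the following facts.

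**(F1)** For each $k$, the set $\Gamma^k_n$ is nonempty for all large $n$. This is the microstates formulation of $\mathcal R^\omega$-embeddability.

**(F2)** For every model, the moments of $(A_k,G_{n_k})$ converge in probability to those of $(X,S)$. Also $\mathbb P(\|G_n\|_\infty\le3)\to1$. These are Voiculescu's asymptotic freeness theorem [V1] and the usual GUE norm bound; see [AGZ, Chapters 2 and 5].

Define
$$v(\varepsilon)=\inf_kh(\Gamma^k+\mathbb B_\varepsilon),\qquad v_0=\lim_{\varepsilon\downarrow0}v(\varepsilon).$$
The function $v$ is nondecreasing. It is finite by (F1) and (13), since for large $n$ the set $\Gamma_n^k+\mathbb B_\varepsilon$ contains a ball of radius $\varepsilon$ and lies in a ball of radius $R\sqrt N+\varepsilon$. Our aim is to show that $v_0>-\infty$.

For $t>0$, call a sequence $E$ of Borel sets *$t$-typical* if
$$\mathbb P(A_k+tG_{n_k}\in E_{n_k})\to1\quad\text{for every model }(A_k).$$

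### Two lemmas

**Lemma 6.** *If $E$ is $t$-typical, then $h(E)\ge v(\varepsilon)-\varepsilon^2/(2t^2)$ for every $\varepsilon>0$. In particular, $h(E)\ge v_0$.*

*Proof.* There is a $k$ such that $\mathbb P(A+tG_n\in E_n)\ge1/2$ for all large $n$ and all $A\in\Gamma^k_n$. Otherwise we could choose a model contradicting typicality.

Put $s=\varepsilon/t$. Any $B\in\Gamma^k_n+\mathbb B_\varepsilon$ can be written as $B=A+tw$ with $A\in\Gamma^k_n$ and $\|w\|_2<s$. Shifting the Gaussian density by $w$ gives
$$\mathbb P(B+tG_n\in E_n)=\mathbb E\Big[\mathbf 1_{\{A+tG_n\in E_n\}}\exp\Big(n^2\langle w,G_n\rangle-\frac{n^2}2\|w\|_2^2\Big)\Big].$$
The variable $\langle w,G_n\rangle$ is centred, with variance at most $s^2/n^2$. By Chebyshev's inequality, it is at least $-2s/n$ with probability at least $3/4$. So for large $n$ the expectation is at least $\frac14e^{-2ns-n^2s^2/2}$. By Fubini's theorem and translation invariance,
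$$\operatorname{vol}E_n=\int\mathbb P(B+tG_n\in E_n)\,dB\ \ge\ \tfrac14e^{-2ns-n^2s^2/2}\operatorname{vol}(\Gamma^k_n+\mathbb B_\varepsilon).$$
This proves the first claim. The second follows by letting $\varepsilon\downarrow0$. ∎

**Lemma 7.** *If $r>\sigma t^2/2$, then $\Gamma^m+\mathbb B_r$ is $t$-typical for every $m$.*

*Proof.* Take $Y$ from Corollary 5. It has the same moments as $X$, so $\|Y\|_\infty<R$. Approximate $Y$ in $\|\cdot\|_2$ by a tuple $q(X,S)$ of self-adjoint polynomials, and put $Y'=f_R(q(X,S))$, entrywise. Then $\|Y'\|_\infty\le R$ and $\|Y'-Y\|_2\le\|q(X,S)-Y\|_2$. For a sufficiently good approximation, the moments of $Y'$ of degree at most $m$ differ from those of $X$ by less than $1/m$, and $\|Y'-X-tS\|_2<r$.

Given a model, put $B_k=f_R(q(A_k,G_{n_k}))$. By (F2) and uniform polynomial approximation of $f_R$ on a bounded interval, the moments of $(A_k,G_{n_k},B_k)$ converge in probability to those of $(X,S,Y')$. Thus, with probability tending to $1$, we have $B_k\in\Gamma^m_{n_k}$ and $\|B_k-A_k-tG_{n_k}\|_2<r$. ∎

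### Proof of Theorem 1

Apply Lemma 6, with $\varepsilon=2r$, to the sets of Lemma 7, and take the infimum over $m$. This gives $v(r)\ge v(2r)-2r^2/t^2$ whenever $t^2<2r/\sigma$. Hence
$$v(r)\ge v(2r)-\sigma r.$$
Summing over $r=\varepsilon/2,\varepsilon/4,\dots$ yields
$$v_0\ge v(\varepsilon)-\sigma\varepsilon>-\infty\qquad(\varepsilon>0).\tag{14}$$

**(i)** Let $0<t\le1$. By (F2), every sequence $\Gamma_{R+3}(X+tS:S;m,\cdot,\gamma)$ is $t$-typical. Lemma 6 therefore gives $\chi(X+tS:S)\ge v_0$.

On the other hand, for $m\ge2$ and $\gamma\le1$, the microstates of $X+tS$ lie in a $\|\cdot\|_2$-ball whose radius is independent of $t$ and of the cutoff. By (13), $\chi(X+tS:S)$ is bounded above as well. It is therefore bounded on $(0,1]$, and $\delta_0(X)=N$.

**(ii)** Fix $m$ and $\gamma$. For small $t$, the moments of $X+tS$ of degree at most $m$ differ from those of $X$ by less than $\gamma$. By (F2), $\Gamma_{R+3}(X;m,\cdot,\gamma)$ is then $t$-typical. Lemma 6 gives
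$$\chi(X)\ge v_0>-\infty.$$

To obtain the constant, apply the Brunn–Minkowski inequality
$$\operatorname{vol}(E+F)^{1/(Nn^2)}\ge\operatorname{vol}(E)^{1/(Nn^2)}+\operatorname{vol}(F)^{1/(Nn^2)}$$
to the open sets $E=\Gamma^k_n+\mathbb B_r$ and $F=\mathbb B_\varepsilon$, which are nonempty for large $n$. Multiply by $\sqrt n$, take the limit superior in $n$, and then the infimum in $k$. By (13),
$$e^{v(r+\varepsilon)/N}\ge e^{v(r)/N}+\beta\varepsilon.$$
By (14), $v(r+\varepsilon)\le v_0+\sigma(r+\varepsilon)$. Letting $r\downarrow0$ gives
$$e^{v_0/N}\big(e^{\sigma\varepsilon/N}-1\big)\ge\beta\varepsilon.$$
Divide by $\varepsilon$ and let $\varepsilon\downarrow0$. Then $e^{v_0/N}\ge N\beta/\sigma$, that is,
$$\chi(X)\ge v_0\ge\frac N2\log\frac{2\pi eN}{\Phi^*(X)}.\qquad∎$$

## 6. An application

For every $-1<q<1$, a finite standard $q$-Gaussian family has Lipschitz conjugate variables [MS, Theorem 1.1] and generates an $\mathcal R^\omega$-embeddable algebra [Śn]. Miyagawa and Speicher deduced $\delta_0=N$ from Dabrowski's theorem. Theorem 1(ii) gives more.

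**Corollary 8.** *For every finite $N$ and every $-1<q<1$, a standard $q$-Gaussian $N$-tuple has finite microstates free entropy.*

To my knowledge, this was previously available only for small $|q|$, for example through free monotone transport [GS].
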